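\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
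\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tot}{\mathrm{Tot}}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title{De Rham representations in the $p$-adic cohomology of the Lubin--Tate tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Galois action on the locally algebraic vectors of Scholze's $p$-adic Jacquet--Langlands functor. For every $p$-adic field $L$, every $n$ and every admissible unitary Banach representation of $\GL_n(L)$, we prove that the multiplicity spaces of the derived locally algebraic vectors are de Rham representations. The same holds for the usual locally algebraic vectors in the lowest non-zero degree. We compute the associated filtered modules from the de Rham complex of the Drinfeld tower. The proof is local. It rests on a de Rham comparison theorem, with admissible Banach coefficients, for the quotient of a Stein space by a proper and cocompact action of a $p$-adic Lie group. As an application, we show that the functor produces derived smooth vectors only from representations which have some.
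\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix a prime $p$, a finite extension $L/\Qp$ and an integer $n\geq 2$. Let $D$ be the central division algebra of invariant $1/n$ over $L$. Let $\breve L$ and $C$ be the completions of the maximal unramified extension and of an algebraic closure of $L$. The Gross--Hopkins period map \cite{GH94} makes the Lubin--Tate space of infinite level a $\GL_n(L)$-torsor over $\bbP^{n-1}_{\breve L}$. An admissible unitary Banach representation $\Pi$ of $\GL_n(L)$ therefore defines a sheaf $\calF_\Pi$ on the projective space. Scholze \cite{Sch18} proved that the groups
\begin{equation}\label{eq:scholze}
\calS^i(\Pi):=H^i(\bbP^{n-1}_C,\calF_\Pi)
\end{equation}
are admissible representations of $D^\times$, with a commuting action of the absolute Galois group $\Gal_L$. With $\ell$-adic coefficients, the tower realizes the classical local Langlands and Jacquet--Langlands correspondences \cite{HT01}. The functors $\calS^i$ are the main local candidate for their $p$-adic versions.

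In a $p$-adic Langlands correspondence, locally algebraic vectors should go together with de Rham representations. In this paper, we consider the resulting question: does $\Gal_L$ act on the locally algebraic vectors of \eqref{eq:scholze} through de Rham representations? When $\Pi$ is a space of $p$-adic automorphic forms, $\calS^i(\Pi)$ is the completed cohomology of a $p$-adically uniformized Shimura variety (see \cite[\S~6]{Sch18} for $n=2$), and one can use the $p$-adic Hodge theory of that variety. For $\GL_2(\Qp)$, the functor has been studied in detail with the help of global methods and of the $p$-adic local Langlands correspondence \cite{Pas22,DPS23,LSW26a}. For $n=2$, it is also accessible through the work of Colmez--Dospinescu--Nizio\l{} on the first cohomology group of the Drinfeld tower \cite{CDN20,CDN23}. For general $n$, Dospinescu--Rodr\'iguez Camargo \cite{DRC24} proved that the functor is compatible with locally analytic vectors and with infinitesimal characters. To our knowledge, the de Rham property for general $\Pi$ was open for every $n\geq 3$.

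The natural statement is a derived one. Let $K\subset D^\times$ be a compact open subgroup and let $W$ be a finite-dimensional locally algebraic representation of $K$. The derived multiplicity spaces of $W$ are the equivariant cohomology groups
\[
H^i_K(W,\Pi):=H^i([\bbP^{n-1}_C/K],W^\vee\otimes\calF_\Pi).
\]
They are finite-dimensional, and there is a $\Gal_L$-equivariant spectral sequence
\begin{equation}\label{eq:HS}
E_2^{a,b}=H^a(K,W^\vee\otimes\calS^b(\Pi))\Longrightarrow H^{a+b}_K(W,\Pi).
\end{equation}

\begin{theorem}[Theorem~\ref{thm:LT}, Corollary~\ref{cor:underived}]\label{thm:intro1}
Let $\Pi$ be an admissible unitary Banach representation of $\GL_n(L)$, and let $K$ and $W$ be as above.
\begin{enumerate}
\item For every $i$, the representation $H^i_K(W,\Pi)$ of $\Gal_L$ is de Rham.
\item If $\calS^b(\Pi)=0$ for all $b<i$, then $\Hom_K(W,\calS^i(\Pi))$ is de Rham.
\item If $\calS^b(\Pi)=0$ for all $b\neq i$, then $H^a(K,W^\vee\otimes\calS^i(\Pi))$ is de Rham for every $a$.
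\end{enumerate}
\end{theorem}

We do not assume that $\Pi$ has a global origin, that it has finite length, or that it has an infinitesimal character.

Our second result computes Fontaine's filtered modules. Let $\calM_K$ be the Drinfeld covering of level $K$, a Stein space of dimension $n-1$ over $\breve L$. The representation $W^\vee$ defines a de Rham local system on $\calM_K$. Let $\DR_W$ be the complex of global sections of the associated filtered de Rham complex. For $W=\mathbf 1$ this is $\Omega^\bullet(\calM_K)$.

\begin{theorem}[Theorem~\ref{thm:LT}]\label{thm:intro2}
There is a natural isomorphism of filtered $\breve L$-vector spaces
\[
\breve L\otimes_L D_{\dR}(H^i_K(W,\Pi))\simeq H^i(\GL_n(L),\DR_W\ho\Pi),
\]
where the right-hand side is continuous hypercohomology. Its Hodge--de Rham spectral sequence degenerates at $E_1$. In particular,
\[
H^i_K(\mathbf 1,\Pi)\otimes_{\Qp}C\simeq\bigoplus_{j=0}^{n-1}H^{i-j}(\GL_n(L),\Omega^j(\calM_K)\ho\Pi)\otimes_{\breve L}C(-j).
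\]
\end{theorem}

The de Rham cohomology of $\calM_K$ is built from smooth representations. This gives a compatibility between $\calS^\bullet$ and the smooth theory.

\begin{theorem}[Theorem~\ref{thm:smooth}]\label{thm:intro3}
Suppose that $H^i_K(W,\Pi)\neq 0$ for some $i$, some $K$ and some smooth $W$. Then $H^a(K_0,\Pi)\neq 0$ for some $a$ and some compact open subgroup $K_0\subset\GL_n(L)$.
\end{theorem}

The isomorphism between the Lubin--Tate and Drinfeld towers identifies $[\bbP^{n-1}_{\breve L}/K]$ with the stack $[\calM_K/\GL_n(L)]$. The sheaf $\calF_\Pi$ becomes constant on $\calM_K$, and $W$ becomes a de Rham local system. Theorems~\ref{thm:intro1} and~\ref{thm:intro2} are then special cases of the following comparison theorem.

\begin{theorem}[Theorem~\ref{thm:dR}]\label{thm:intro4}
Let $X$ be a smooth Stein space over a complete discretely valued extension $k$ of $\Qp$ with perfect residue field. Let $G$ be a $p$-adic Lie group acting continuously, properly and cocompactly on $X$. Let $\bbL$ be a $G$-equivariant de Rham $\Zp$-local system on $X$, with associated filtered connection $\calE$, and let $\Pi$ be an admissible unitary Banach representation of $G$. Then $H^i([X/G]_C,\bbL\otimes\Pi)$ is a finite-dimensional de Rham representation of $\Gal_k$, and
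\[
D_{\dR}\big(H^i([X/G]_C,\bbL\otimes\Pi)\big)\simeq H^i\big(G,(\calE\otimes\Omega^\bullet)(X)\ho\Pi\big).
\]
\end{theorem}

If $G$ is discrete and acts freely and $\Pi=\Qp$, this is Scholze's comparison theorem \cite{Sch13} for the proper space $X/G$, and we follow the same two steps. The first is a primitive comparison theorem. We cover $X$ by the translates of one affinoid and compare the \v Cech complexes of larger and larger affinoids. This Cartan--Serre argument is the one of \cite[\S~5]{Sch13} and \cite[\S~3]{Sch18}. We use the coverings, and the formulation by a quotient category, with which Li--Su--Wu \cite{LSW26b} treat coherent cohomology. The second step is a Poincar\'e lemma. Without the group action, it is known to compute the cohomology of $\bbB_{\dR}$ on non-proper spaces \cite{Bos21}. Here we need it on the stack $[X/G]$, at the level of complexes, since de Rham representations are not stable under extensions. We show that the sheaf $\OB_{\dR}$ descends to the stack, and we map the continuous cochains of $G$ with values in the de Rham complex to its sections.

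\begin{remark}
By Serre duality, the groups $H^a(\GL_n(L),\Omega^j(\calM_K)\ho\Pi)$ can be viewed as extension groups from compactly supported coherent cohomology to $\Pi$. Extension groups of this kind are finite-dimensional for all admissible locally analytic representations, by \cite[Prop.~1.3, Thm.~1.4]{LSW26b}. In the unitary case, Theorem~\ref{thm:intro2} identifies them with the Hodge--Tate components of a Galois representation. The degeneration is special to this case. It implies that an invariant $\Pi$-valued differential form is closed, which fails for the tautological invariant function with values in $\calO(\calM_K)^\vee$.
\end{remark}

\begin{remark}
Two related questions are not answered here. When several $\calS^b(\Pi)$ are non-zero, a class in $\Hom_K(W,\calS^i(\Pi))$ may not survive in \eqref{eq:HS}, and we only prove that the subspace of surviving classes is de Rham. We also do not compute the Weil--Deligne representation attached to $H^i_K(W,\Pi)$.
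\end{remark}

\noindent\textbf{Convention and Notation.} We denote by $k$ a complete discretely valued extension of $\Qp$ with perfect residue field, by $C$ the completion of an algebraic closure, and by $\Gal_k$ its Galois group. We write $B_{\dR}^+$, $B_{\dR}$ and $t$ for Fontaine's objects, and $D_{\dR}(V)=(V\otimes B_{\dR})^{\Gal_k}$. We use Tate's theorem \cite{Tat67}: $C^{\Gal_k}=k$, and $H^0(\Gal_k,C(j))=H^1(\Gal_k,C(j))=0$ for $j\neq0$.

We identify a rigid space with its diamond, and a locally profinite set with the sheaf it represents. Sheaf cohomology is taken in the $v$-topology. For \'etale sheaves it agrees with \'etale cohomology \cite[\S~14]{Sch17}. The sheaves $\hO$, $\calO^+$, $\calO^{\flat+}$, $\mathbb A_{\inf}$ and $\bbB_{\dR}$ are those of \cite{Sch13}, considered on the $v$-site, and $\xi$ is a local generator of the kernel of $\theta:\mathbb A_{\inf}\to\calO^+$. We put $\bbB_m=\bbB_{\dR}^+/\xi^m$. For a filtered object $F$, we put $F^{[a,b)}=\Fil^aF/\Fil^bF$. The notation $U\Subset V$ means that the affinoid $U$ is relatively compact in the affinoid $V$.

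A unitary Banach representation of $G$ is a $\Qp$-Banach space $\Pi$ with a continuous action and a $G$-stable open bounded lattice $\Pi^\circ$. It is admissible if $\Pi^\circ/p$ is. All our constructions are functorial, so they apply to coefficients in a finite extension of $\Qp$. Completed tensor products with $\Pi$ are over $\Qp$. Group cohomology is continuous, and $\calC(S,-)$ denotes continuous functions on $S$.

A Banach space $P$ over a discretely valued field is isomorphic to some $c_0(I)$. Hence $-\ho P$ preserves short exact sequences of Fr\'echet spaces. So does $\calC(S,-)$ when $S$ is a countable disjoint union of profinite sets. We use this without further comment.
\\
\\
\noindent\textbf{Overview.} In \S~\ref{sec:finite} we prove finiteness and the primitive comparison theorem for $[X/G]$. In \S~\ref{sec:period} we construct the period sheaves on this stack, and in \S~\ref{sec:comparison} we prove Theorem~\ref{thm:intro4}. The Lubin--Tate tower is treated in \S~\ref{sec:LT}.

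\section{Finiteness and the primitive comparison theorem}\label{sec:finite}
In this section, we compare the cohomology of $[X/G]_C$ with admissible coefficients to the cohomology of period sheaves (Corollary~\ref{cor:primitive}).

\subsection{Cocompact actions on Stein spaces}
Let $X$ be a non-empty smooth separated rigid space of pure dimension $d$ over $k$, and let $G$ be a $p$-adic Lie group acting on $X$. Until the end of \S~\ref{sec:comparison} we make the following assumption, which spells out the hypotheses of Theorem~\ref{thm:intro4}.

\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}
\item The space $X$ is the union of affinoid opens $U_0\Subset U_1\Subset\cdots$, and each map $\calO(U_{r+1})\to\calO(U_r)$ has dense image.
\item Every affinoid open $U\subset X$ is stable under a compact open subgroup of $G$, which acts continuously on $\calO(U)$.
\item The sets $\{g\in G\mid gU_r\cap U_r\neq\emptyset\}$ are compact, and the translates of $U_0$ cover $X$.
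\end{enumerate}
\end{assumption}

By (3), the group $G$ is a countable union of compact sets. By (2), it acts on the diamond of $X$, and we form the $v$-stack $\calX=[X/G]$. A smooth representation $\pi$ of $G$ defines a sheaf on $\calX$, still denoted by $\pi$, whose pullback to $X$ is constant. A $G$-equivariant local system on $X$ means a local system of finite rank on $\calX$.

Suppose that the compact open subgroup $K\subset G$ stabilizes $U_r$. Then $[U_r/K]\to\calX$ is a cover. As in \cite[\S~3.3]{LSW26b}, the term of degree $a$ of its \v Cech nerve is
\begin{equation}\label{eq:nerve}
\coprod_{\alpha=(g_0,\dots,g_a)\in G\backslash(G/K)^{a+1}}[U_{r,\alpha}/K_\alpha],\qquad U_{r,\alpha}=\bigcap_s g_sU_r,\quad K_\alpha=\bigcap_s g_sKg_s^{-1}.
\end{equation}
One sees this by pulling back to $X$, where the cover becomes $\coprod_{g\in G/K}gU_r\to X$. The spaces $U_{r,\alpha}$ are affinoid, and for given $a$ and $r$ only finitely many of them are non-empty.

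The \v Cech nerve of $U_{r,\alpha}\to[U_{r,\alpha}/K_\alpha]$ consists of quasi-compact and quasi-separated spaces. It follows that $H^i(\calX_C,-)$ commutes with filtered colimits of sheaves. It also follows that, for an \'etale torsion sheaf $F$ on $\calX$, the group $H^i(\calX_C,F)$ is the colimit of the groups $H^i(\calX_{k'},F)$ over the finite extensions $k'/k$. So $\Gal_k$ acts smoothly on it.

\subsection{A Cartan--Serre argument}
The almost finitely generated $\calO_C$-modules form a Serre subcategory of the category of $\calO_C$-modules \cite[\S~2]{Sch13}. We call a linear map \emph{small} if its image is almost finitely generated. Equivalently, it is zero in the quotient category. The next lemma is a variant of \cite[Lem.~5.4]{Sch13}, and its proof follows that of \cite[Lem.~4.14]{LSW26b}.

\begin{lemma}\label{lem:small}
Consider $i+1$ composable morphisms of first quadrant spectral sequences of $\calO_C$-modules. Suppose that each of them is small on $E_1^{a,b}$ whenever $a+b=i$. Then their composite is small on the abutment in degree $i$.
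\end{lemma}
\begin{proof}
We work in the quotient category, to which the projection is exact. Each morphism vanishes on $E_1^{a,b}$, hence on $E_\infty^{a,b}$, for $a+b=i$. So it sends $\Fil^aH^i$ to $\Fil^{a+1}H^i$. Finally $\Fil^0H^i=H^i$ and $\Fil^{i+1}H^i=0$.
\end{proof}

The geometric input is the following result of Scholze.

\begin{lemma}[{\cite[Lem.~5.6]{Sch13}, \cite[\S~3]{Sch18}}]\label{lem:scholze}
Let $U\Subset V$ be smooth affinoid spaces over $C$. Then $H^i(V,\calO^+/p)\to H^i(U,\calO^+/p)$ is small for every $i$.
\end{lemma}

\begin{proposition}\label{prop:afg}
Let $\pi$ be an admissible smooth $\Fp$-representation of $G$, let $\overline\bbL$ be an $\Fp$-local system on $\calX$, and put $F=\overline\bbL\otimes\pi$. Then $H^i(\calX_C,F\otimes\calO^+/p)$ is almost finitely generated for every $i$.
\end{proposition}
\begin{proof}
We may assume that $\overline\bbL$ has constant rank $e$. Let $X'\to X$ be its finite \'etale space of frames. Then $\calX=[X'/(G\times\GL_e(\Fp))]$, and $F$ comes from the admissible representation $\Fp^e\otimes\pi$. After replacing $X$ by $X'$ and the $U_r$ by their preimages, we may therefore assume that $F=\pi$.

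Let $K$ be a compact open subgroup and let $V$ be a $K$-stable affinoid open of $X_C$. The ring $\Fp[[K]]$ is Noetherian and the dual of $\pi$ is finitely generated over it. So $\pi|_K$ has a right resolution by representations $\calC(K,\Fp)^{\oplus n_a}$, $a\geq0$. Let $q:V\to[V/K]$ be the projection. Then $Rq_*(\calO^+/p)$ is almost isomorphic to $\calC(K,\Fp)\otimes\calO^+/p$, as one checks on affinoid perfectoid spaces over which $q$ is a trivial torsor. We obtain a spectral sequence of almost modules
\[
E_1^{a,c}=H^c(V,\calO^+/p)^{\oplus n_a}\Longrightarrow H^{a+c}([V/K],\pi\otimes\calO^+/p),
\]
functorial in $V$. By Lemmas~\ref{lem:small} and~\ref{lem:scholze}, for any chain $V_0\Subset\cdots\Subset V_{i+1}$ of $K$-stable affinoids, the map
\begin{equation}\label{eq:smallK}
H^b([V_{i+1}/K],\pi\otimes\calO^+/p)\to H^b([V_0/K],\pi\otimes\calO^+/p)
\end{equation}
is small for all $b\leq i$.

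Now choose $K$ stabilizing $U_r$ for all $r\leq(i+1)^2$. For each such $r$, the nerve \eqref{eq:nerve} gives a spectral sequence
\[
E_1^{a,b}(r)=\bigoplus_{\alpha\in G\backslash(G/K)^{a+1}}H^b([U_{r,\alpha,C}/K_\alpha],\pi\otimes\calO^+/p)\Longrightarrow H^{a+b}(\calX_C,\pi\otimes\calO^+/p),
\]
in which the sums are finite. Restriction defines morphisms $E(r+1)\to E(r)$ which are the identity on the abutment. We have $U_{r,\alpha}\Subset U_{r+1,\alpha}$. So by \eqref{eq:smallK}, the morphism $E(r+i+1)\to E(r)$ is small on $E_1^{a,b}$ for $b\leq i$. By Lemma~\ref{lem:small}, the identity of $H^i(\calX_C,\pi\otimes\calO^+/p)$ is small.
\end{proof}

For the Drinfeld tower, the next theorem is contained in \cite[\S~3]{Sch18}, where it is proved on the Lubin--Tate side.

\begin{theorem}\label{thm:primitive}
With $F$ as in Proposition~\ref{prop:afg}, the group $H^i(\calX_C,F)$ is finite, and the map
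\[
H^i(\calX_C,F)\otimes\calO_C/p\to H^i(\calX_C,F\otimes\calO^+/p)
\]
is an almost isomorphism.
\end{theorem}
\begin{proof}
We argue as in the proof of \cite[Thm.~5.1]{Sch13}. Let $\varpi\in C^\flat$ satisfy $\varpi^\sharp=p$, and put $M_s=H^i(\calX_C,F\otimes\calO^{\flat+}/\varpi^s)$. The module $M_1$ is almost finitely generated by Proposition~\ref{prop:afg}. Reduction and multiplication by $\varpi$ give maps between the $M_s$ for which $M_1\to M_{s+1}\to M_s$ is exact. Frobenius gives compatible semilinear isomorphisms $M_s\simeq M_{ps}$. In this situation, \cite[Lem.~2.12]{Sch13} provides an integer $h_i$ and almost isomorphisms $M_s\simeq(\calO_{C^\flat}/\varpi^s)^{h_i}$, compatible with reduction and with Frobenius.

Put $\mathcal A=(\varprojlim_sF\otimes\calO^{\flat+}/\varpi^s)[1/\varpi]$. Cohomology commutes with inverting $\varpi$, so $H^i(\calX_C,\mathcal A)\simeq(C^\flat)^{h_i}$ compatibly with Frobenius. The sequence
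\[
0\to F\to\mathcal A\xrightarrow{\varphi-1}\mathcal A\to0
\]
is exact. Indeed, locally $F$ is a direct sum of copies of $\Fp$ and $\mathcal A$ is the completed direct sum of copies of $\calO^\flat$. The map $\varphi-1$ is bijective on $\varpi\widehat\bigoplus\calO^{\flat+}$. Modulo this subsheaf, a local section has only finitely many non-zero coordinates, and the usual Artin--Schreier sequence applies to them.

Since $\varphi-1$ is surjective on $C^\flat$, we get $H^i(\calX_C,F)=\Fp^{h_i}\subset(C^\flat)^{h_i}$. Both assertions follow.
\end{proof}

\subsection{Banach coefficients}
Let $\Pi$ be a unitary Banach representation of $G$. We define a sheaf on $\calX$ by
\[
\bbB_{m,\Pi}:=\Big(\varprojlim_s\,(\Pi^\circ/p^s)\otimes_{\Zp}\mathbb A_{\inf}/\xi^m\Big)[1/p].
\]
Let $Y=\Spa(R,R^+)$ be affinoid perfectoid over $X$. On $Y$ the sheaf $\Pi^\circ/p^s$ is constant and free over $\bbZ/p^s$, and $\calO^+/p$ is almost acyclic. Hence
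\begin{equation}\label{eq:acyclic}
R\Gamma(Y,\bbB_{m,\Pi})=\bbB_m(R)\ho\Pi.
\end{equation}
For a sheaf $N$ of $\bbB_m$-modules we put $N_\Pi=N\otimes_{\bbB_m}\bbB_{m,\Pi}$. This does not change when $m$ is increased. For a $\Zp$-local system $\bbL$ on $\calX$ we put
\[
H^i(\calX_C,\bbL\otimes\Pi):=\Big(\varprojlim_sH^i(\calX_C,\bbL\otimes\Pi^\circ/p^s)\Big)[1/p].
\]

\begin{corollary}\label{cor:primitive}
Suppose that $\Pi$ is admissible. Then $V^i=H^i(\calX_C,\bbL\otimes\Pi)$ is a finite-dimensional continuous representation of $\Gal_k$. For all $a\leq b$, the natural $\Gal_k$-equivariant map
\[
V^i\otimes_{\Qp}B_{\dR}^{[a,b)}\to H^i\big(\calX_C,\bbL\otimes(\bbB_{\dR}^{[a,b)})_\Pi\big)
\]
is an isomorphism.
\end{corollary}
\begin{proof}
Put $F_s=\bbL\otimes\Pi^\circ/p^s$ and $N=R\varprojlim_sR\Gamma(\calX_C,F_s)$. This complex is derived $p$-complete, and $N\otimes^L\Fp=R\Gamma(\calX_C,F_1)$ has finite cohomology groups. So $H^i(N)$ is a finitely generated $\Zp$-module. It is the inverse limit of the finite $\Gal_k$-modules $H^i(\calX_C,F_s)$, which proves the first assertion.

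The map $N\otimes_{\Zp}\calO_C\to R\varprojlim_sR\Gamma(\calX_C,F_s\otimes\calO^+)$ has derived $p$-complete source and target. It is an almost isomorphism modulo $p$ by Theorem~\ref{thm:primitive}, so it is an almost isomorphism. Inverting $p$ gives the case $[a,b)=[0,1)$. The general case follows by twisting and by the five lemma.
\end{proof}

\section{Period sheaves on the quotient stack}\label{sec:period}
In this section, we descend the Poincar\'e lemma from $X$ to $\calX$ and compute the cohomology of its terms. Here $\Pi$ is any unitary Banach representation of $G$.

\subsection{The structural period sheaf}\label{subsec:OB}
Consider the maps $x:Y=\Spa(R,R^+)\to X$, with $Y$ affinoid perfectoid, which factor through an affinoid open $U=\Spa A$ admitting \'etale coordinates $T_1,\dots,T_d\in A^\circ$. They form a basis of the $v$-site of $X$. The ring $\bbB_m(R)$ is a Banach $k$-algebra. Let $J_x$ be the kernel of $x^*\otimes\theta:A\ho_k\bbB_m(R)\to R$, and put
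\[
\OB_m(x):=(A\ho_k\bbB_m(R))/J_x^m.
\]
This is the ring of functions on an infinitesimal neighbourhood of the graph of $x$. It does not depend on $U$.

\begin{lemma}\label{lem:local}
Choose lifts $\widetilde T_i\in\mathbb A_{\inf}(R^+)$ of the $x^*T_i$, and put $u_i=T_i\otimes1-1\otimes\widetilde T_i$. Then
\[
\OB_m(x)=\bbB_m(R)[u_1,\dots,u_d]/(\xi,u_1,\dots,u_d)^m.
\]
\end{lemma}
\begin{proof}
The algebra $A$ is \'etale over $k\langle T_1,\dots,T_d\rangle$, and $\bbB_m(R)\to R$ has nilpotent kernel. So $x^*$ lifts to a continuous map $\sigma:A\to\bbB_m(R)$ with $\sigma(T_i)=\widetilde T_i$, cf.\ \cite[Lem.~6.11]{Sch13}. Let $I$ be the ideal of the diagonal in $A\ho_kA$. Then $(A\ho_kA)/I^m=A[u]/(u)^m$, and $J_x$ is generated by $\xi$ and $(1\otimes\sigma)(I)$. The lemma follows by base change along $\sigma$.
\end{proof}

Thus $\OB_m$ is a $v$-sheaf, locally a finite direct sum of sheaves $\bbB_j$. We put $\OB_{\dR}^+=\varprojlim_m\OB_m$, filtered by the kernels of the projections. We put
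\[
\OB_{\dR}=\OB_{\dR}^+[1/\xi],\qquad\Fil^j\OB_{\dR}=\sum_i\xi^{-i}\Fil^{i+j}\OB_{\dR}^+,\qquad\OC=\gr^0\OB_{\dR}.
\]
Then $\gr^j\OB_{\dR}=\OC(j)$. On the pro-\'etale site of $X$ these are the sheaves of \cite[\S~6]{Sch13}, as amended in the corrigendum. For a vector bundle $\calF$ on $X$, we write $\calF\otimes\OB_m$ for the sheaf $x\mapsto\calF(U)\otimes_A\OB_m(x)$, and similarly for the other sheaves. The differential of $A$ induces a $\bbB_{\dR}$-linear connection on $\OB_{\dR}$. We filter the complex $\Omega^\bullet\otimes\OB_{\dR}$ by placing $\Omega^q$ in filtration $q$.

\begin{proposition}\label{prop:descent}
The filtered complex $\Omega^\bullet\otimes\OB_{\dR}$ descends to $\calX$. For all $a\leq b$, the map
\[
(\bbB_{\dR}^{[a,b)})_\Pi\to\big((\Omega^\bullet\otimes\OB_{\dR})^{[a,b)}\big)_\Pi
\]
is a filtered quasi-isomorphism of complexes of sheaves on $\calX$.
\end{proposition}
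\begin{proof}
Let $x$ be as above and let $g:|Y|\to G$ be continuous. We have to identify the values of the complex at $x$ and at $gx$. Let $K$ be a compact open subgroup acting continuously on $A$. After decomposing $Y$ into open and closed subsets, we may write $g=g_0h$ with $g_0\in G$ and $h:|Y|\to K$. Put $A'=\calO(g_0U)$.

By continuity of the action, the pullbacks along the $g(y)$, $y\in|Y|$, define an isomorphism $\calC(|Y|,A')\simeq\calC(|Y|,A)$ of Banach algebras over $\calC(|Y|,k)$. Lifting idempotents gives a continuous map $\calC(|Y|,k)\to\bbB_m(R)$. By base change along it we obtain an isomorphism of $\bbB_m(R)$-algebras
\[
g^*:A'\ho_k\bbB_m(R)\xrightarrow{\sim}A\ho_k\bbB_m(R).
\]
Its composite with $x^*\otimes\theta$ is $(gx)^*\otimes\theta$, so it takes $J_{gx}$ to $J_x$. The same construction applies to the modules $\Omega^q$, commutes with the differential, and is compatible with products in $G$. This is the descent datum.

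The second assertion is local. By Lemma~\ref{lem:local}, the complex $(\Omega^\bullet\otimes\OB_{\dR})^{[a,b)}$ is locally the tensor product over $\mathbb Q$ of $\bbB_{\dR}^{[a,b)}$ with the de Rham complex of the polynomial ring $\mathbb Q[u_1/\xi,\dots,u_d/\xi]$. The filtration is that of the first factor. Applying $(-)_\Pi$ only changes the first factor, and the second factor is a resolution of $\mathbb Q$.
\end{proof}

\subsection{A local computation}
Let $\calF$ be a vector bundle on $X$, let $U$ be an affinoid open, and let $S$ be a profinite set. We have $\calC(S,\calF(U)\ho\Pi)=\calF(U)\ho_k\calC(S,k)\ho\Pi$. A map $\Spa(R,R^+)\to S\times U$ gives a map $\calC(S,k)\to\bbB_m(R)$. Using \eqref{eq:acyclic} and Lemma~\ref{lem:local}, we obtain
\begin{equation}\label{eq:iota}
\iota:\calC(S,\calF(U)\ho\Pi)\to H^0\big(S\times U,(\calF\otimes\OB_m)_\Pi\big).
\end{equation}
By gluing, $\iota$ is also defined for $U=X$ and for locally profinite $S$. For $m=1$ we have $\OB_1=\hO\subset\OC$. In this case, the same construction over $C$ extends $\iota$ to the completed tensor product with $C$.

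\begin{lemma}\label{lem:OC}
Let $U$ be an affinoid open of $X$ or $X$ itself. Let $S$ be a countable disjoint union of profinite sets. Then $\iota$ induces a quasi-isomorphism
\[
\calC(S,\calF(U)\ho\Pi)\ho_kC\xrightarrow{\sim}R\Gamma\big(S\times U_C,(\calF\otimes\OC)_\Pi\big).
\]
\end{lemma}
\begin{proof}
For $S$ a point and $\Pi=\Qp$, this is \cite[Prop.~6.16]{Sch13}. We check that its proof allows Banach coefficients. Suppose first that $S$ is profinite, that $\calF|_U=\calO_U$, and that $U=\Spa A$ has a map to the torus which is a composite of rational embeddings and finite \'etale maps. Put $P=\calC(S,\Pi)$ and $A_C=A\ho_kC$.

Extracting $p$-power roots of the coordinates gives an affinoid perfectoid cover of $U_C$, with ring of functions $R_\infty$ and Galois group $\Gamma=\Zp^d$. There is a $\Gamma$-stable decomposition $R_\infty=A_C\oplus R'$ with $R\Gamma(\Gamma,R')=0$ \cite[Lem.~6.18]{Sch13}. Moreover $\OC(R_\infty)=R_\infty[v_1,\dots,v_d]$, where $v_i=t^{-1}\log([T_i^\flat]/T_i)$, and $\Gamma$ acts on the $v_i$ by translations. By \eqref{eq:acyclic}, the right-hand side of the lemma is
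\[
\varinjlim_eR\Gamma\big(\Gamma,(R_\infty\ho P)\otimes\Qp[v]_{\deg\leq e}\big).
\]
The complex $R\Gamma(\Gamma,R')$ is an exact complex of Banach spaces, so $R\Gamma(\Gamma,R'\ho P)=0$. Since $\Gamma$ acts unipotently on $\Qp[v]_{\deg\leq e}$, the summand $R'$ contributes nothing. The summand $A_C$ contributes $(A_C\ho P)\otimes R\Gamma(\Gamma,\Qp[v])$. This equals $A_C\ho P$, because the difference operator on polynomials in one variable is surjective with kernel $\Qp$.

A general affinoid $U$ has a finite cover by rational subsets of the above kind, and their intersections are again of this kind. We conclude for $U$ by Tate's acyclicity theorem.

In general, write $S$ as an increasing union of compact open subsets $S_r$. If $U=X$, the cohomology is the derived inverse limit of the Banach spaces $\calC(S_r,\calF(U_r)\ho\Pi)\ho_kC$. The transition maps have dense image, so $R^1\varprojlim$ vanishes, and the inverse limit is the left-hand side of the lemma. If $U$ is affinoid, the same argument applies with $U$ in place of $U_r$.
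\end{proof}

\subsection{Equivariant de Rham local systems}\label{subsec:dRloc}
Let $\bbL$ be a $\Zp$-local system on $\calX$. We say that $\bbL$ is \emph{de Rham} if its pullback to $X$ is de Rham in the sense of \cite[Def.~8.3]{Sch13}. This means that $U\mapsto H^0(U,\bbL\otimes\OB_{\dR})$ is a vector bundle $\calE$ on $X$, with an integrable connection and a filtration by subbundles satisfying Griffiths transversality, and that the natural map
\begin{equation}\label{eq:assoc}
\calE\otimes\OB_{\dR}\to\bbL\otimes\OB_{\dR}
\end{equation}
is a horizontal filtered isomorphism on the pro-\'etale site. It is then one on the $v$-site as well, since over an affinoid perfectoid pro-\'etale cover it is given by the same matrix.

Each element of $G$ acts on $\calE$ by transport of structure, and preserves the connection and the filtration. Let $\DR(\calE)=\calE\otimes\Omega^\bullet$ be the de Rham complex with its usual filtration. By cocompactness there are integers $a\leq b$ with
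\begin{equation}\label{eq:ab}
\Fil^a\DR(\calE)=\DR(\calE),\qquad\Fil^b\DR(\calE)=0.
\end{equation}
We fix them until the end of \S~\ref{sec:comparison}.

\begin{lemma}\label{lem:continuous}
The action of $G$ on the Fr\'echet spaces $(\calE\otimes\Omega^q)(X)$ is continuous.
\end{lemma}
\begin{proof}
Let $U$ be an affinoid open stable under a compact open subgroup $K$. It suffices to show that $K$ acts continuously on $\calE(U)$. Put $N=\bbL\otimes\OB_{\dR}^{[a,b)}$. By \eqref{eq:assoc}, for $a\leq j<b$ we have $\gr^jN=\bigoplus_l\gr^l\calE\otimes\OC(j-l)$ on $X$. Let $S$ be a profinite set. Lemma~\ref{lem:OC} for $\Pi=\Qp$ and Tate's theorem give
\[
H^0(S\times U,\gr^jN)=\calC(S,\gr^j\calE(U)).
\]
By descending induction on the filtration, $\iota:\calC(S,\calE(U))\to H^0(S\times U,N)$ is bijective.

The sheaf $N$ is defined on $\calX$ by Proposition~\ref{prop:descent}. So pullback along the action $K\times U\to U$ gives a map $\calE(U)\to\calC(K,\calE(U))$. Restricting to the points of $K$, we see that it sends $e$ to $g\mapsto g^*e$. Hence the orbit maps are continuous. Each $g^*$ is continuous, being semilinear on a finite $\calO(U)$-module. We conclude by the Banach--Steinhaus theorem.
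\end{proof}

\section{The comparison theorem}\label{sec:comparison}
In this section, we prove Theorem~\ref{thm:intro4}. We keep the notation of \S~\ref{subsec:dRloc}, we assume that $\Pi$ is admissible, and we put $V^i=H^i(\calX_C,\bbL\otimes\Pi)$.

\subsection{The period map}
Consider the complex of continuous cochains
\[
\calK:=\Tot\,\calC\big(G^\bullet,\DR(\calE)(X)\ho\Pi\big),
\]
filtered by the filtration of $\DR(\calE)$. It is a complex of Fr\'echet spaces over $k$. Since $X$ is Stein, $\gr^j\calK$ is the complex of continuous cochains with values in $(\gr^j\DR(\calE))(X)\ho\Pi$. Consider also the filtered complex of sheaves on $\calX$
\[
\calD:=\bbL\otimes\big((\Omega^\bullet\otimes\OB_{\dR})^{[a,b)}\big)_\Pi.
\]
By Proposition~\ref{prop:descent} and Corollary~\ref{cor:primitive}, for $a\leq j<b$ we have
\begin{equation}\label{eq:target}
H^i(\calX_C,\Fil^j\calD)=V^i\otimes B_{\dR}^{[j,b)},\qquad H^i(\calX_C,\gr^j\calD)=V^i\otimes C(j).
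\end{equation}

The \v Cech nerve of $X\to\calX$ is $G^\bullet\times X$. Composing \eqref{eq:iota}, for $m\geq b-a$, with \eqref{eq:assoc}, we get maps of filtered complexes
\[
\calC\big(G^r,\DR(\calE)(X)\ho\Pi\big)\to\Gamma(G^r\times X,\calD),\qquad r\geq0.
\]
We claim that they commute with the cosimplicial structure maps. Let $Y$ be an object of the basis of \S~\ref{subsec:OB} on which $\bbL$ is trivial. Over $Y$, each term of $\calD$ is a direct sum of copies of $\bbB_{b-a,\Pi}$. By \eqref{eq:acyclic}, a section over $S\times Y$, with $S$ profinite, is therefore determined by its restrictions to the $\{s\}\times Y$. So the claim can be checked at each point of $G^r$. There it says that $\iota$ and \eqref{eq:assoc} commute with the action of each element of $G$, which holds by transport of structure.

We obtain morphisms in the filtered derived category
\begin{equation}\label{eq:alpha}
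\alpha:\calK\to\Tot\,\Gamma(G^\bullet\times X,\calD)\to R\Gamma(\calX,\calD)\to R\Gamma(\calX_C,\calD).
\end{equation}
As $\alpha$ factors through the cohomology of $\calX$, the classes in its image are fixed by $\Gal_k$. The same holds for the maps $\alpha_j:H^i(\gr^j\calK)\to V^i\otimes C(j)$ induced on the graded pieces.

\subsection{The Hodge--Tate decomposition}
\begin{lemma}\label{lem:frechet}
Let $N$ be a complex of Fr\'echet spaces over $k$ such that each $H^i(N\ho_kC)$ is finite-dimensional over $C$. Then $H^i(N)\otimes_kC\to H^i(N\ho_kC)$ is an isomorphism for every $i$.
\end{lemma}
\begin{proof}
A finite-dimensional $k$-subspace $C_0\subset C$ has a closed complement, so $H^i(N)\otimes_kC_0$ injects into $H^i(N\ho_kC)$. Hence the map of the lemma is injective, and $H^i(N)$ is finite-dimensional for all $i$. By the open mapping theorem, the differentials of $N$ have closed image. We conclude by the exactness of $-\ho_kC$ on Fr\'echet spaces.
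\end{proof}

\begin{proposition}\label{prop:HT}
The maps $\alpha_j$ induce a $\Gal_k$-equivariant isomorphism
\[
\bigoplus_{a\leq j<b}H^i(\gr^j\calK)\otimes_kC(-j)\xrightarrow{\sim}V^i\otimes_{\Qp}C.
\]
\end{proposition}
\begin{proof}
Put $\calD_0=\bbL\otimes(\gr^0(\Omega^\bullet\otimes\OB_{\dR}))_\Pi$. Then $\gr^j\calD=\calD_0(j)$ for $a\leq j<b$, and $H^i(\calX_C,\calD_0)=V^i\otimes C$. Twisting the graded pieces of \eqref{eq:alpha} and extending scalars, we get a morphism
\begin{equation}\label{eq:HTmap}
\bigoplus_j\gr^j\calK\ho_kC(-j)\to\Tot\,R\Gamma(G^\bullet\times X_C,\calD_0)=R\Gamma(\calX_C,\calD_0).
\end{equation}
By \eqref{eq:assoc}, the term of degree $q$ of $\calD_0$ restricts on $X$ to $\bigoplus_j(\calF^{j,q}\otimes\OC)_\Pi(-j)$, where $\calF^{j,q}=\gr^{j-q}\calE\otimes\Omega^q$. In cosimplicial degree $r$ and form degree $q$, the morphism \eqref{eq:HTmap} is the sum over $j$ of the twists of
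\[
\calC(G^r,\calF^{j,q}(X)\ho\Pi)\ho_kC\to R\Gamma\big(G^r\times X_C,(\calF^{j,q}\otimes\OC)_\Pi\big).
\]
These are quasi-isomorphisms by Lemma~\ref{lem:OC}. So \eqref{eq:HTmap} is a quasi-isomorphism. Its target has finite-dimensional cohomology groups, and we conclude by Lemma~\ref{lem:frechet}.
\end{proof}

\subsection{The de Rham comparison}
\begin{theorem}\label{thm:dR}
Let $X$ and $G$ satisfy Assumption~\ref{ass}. Let $\bbL$ be a de Rham $\Zp$-local system on $[X/G]$, and let $\Pi$ be an admissible unitary Banach representation of $G$.
\begin{enumerate}
\item The spectral sequence of the filtered complex $\calK$ degenerates at $E_1$.
\item The representation $V^i=H^i([X/G]_C,\bbL\otimes\Pi)$ is finite-dimensional and de Rham.
\item The map $\alpha$ induces a filtered isomorphism $H^i(G,\DR(\calE)(X)\ho\Pi)\simeq D_{\dR}(V^i)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The map $\alpha$ gives a morphism from the spectral sequence of $\calK$ to that of $R\Gamma(\calX_C,\calD)$. Both filtrations are finite. The second spectral sequence degenerates at $E_1$ by \eqref{eq:target}. The morphism is injective on $E_1$ by Proposition~\ref{prop:HT}. By induction on the page, all differentials of the first spectral sequence vanish. This proves (1).

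It follows that $\gr^jH^i(\calK)=H^i(\gr^j\calK)$. By Proposition~\ref{prop:HT}, we have $\dim_kH^i(\calK)=\dim_{\Qp}V^i$, and the filtered map
\begin{equation}\label{eq:final}
H^i(\alpha):H^i(\calK)\to\big(V^i\otimes B_{\dR}^{[a,b)}\big)^{\Gal_k}
\end{equation}
is injective on graded pieces.

Let $j\notin[a,b)$. By Proposition~\ref{prop:HT}, $V^i\otimes C(j)$ is a sum of twists $C(l)$ with $l\neq0$. So it has no $H^0$ and no $H^1$ for $\Gal_k$. Applied to $j<a$, this shows that $D_{\dR}(V^i)=(V^i\otimes t^aB_{\dR}^+)^{\Gal_k}$. Applied to $j\geq b$, it shows that an invariant modulo $t^b$ lifts uniquely to an invariant modulo every higher power of $t$. Hence the target of \eqref{eq:final} is $D_{\dR}(V^i)$, with its filtration.

We deduce that $\dim_kD_{\dR}(V^i)\geq\dim_{\Qp}V^i$. The opposite inequality holds for every representation, so $V^i$ is de Rham. The map \eqref{eq:final} is then injective on graded pieces between spaces of the same dimension, so it is a filtered isomorphism.
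\end{proof}

\section{Application to the Lubin--Tate tower}\label{sec:LT}
In this section, we deduce Theorems~\ref{thm:intro1}, \ref{thm:intro2} and~\ref{thm:intro3}. We take $k=\breve L$ and $G=\GL_n(L)$. From now on, $K$ denotes a compact open subgroup of $D^\times$.

\subsection{The two towers}
We recall the isomorphism of Faltings and Fargues \cite{FGL08}, in the form of \cite[Thm.~7.2.3]{SW13}. There is a diamond $\calM_\infty$ over $\breve L$, with commuting actions of $G$ and $D^\times$, which has the following properties.
\begin{enumerate}
\item The period map $\calM_\infty\to\bbP^{n-1}_{\breve L}$ is a $D^\times$-equivariant $G$-torsor.
\item The quotient $\calM_K=\calM_\infty/K$ is the Drinfeld covering of level $K$ \cite{Dri76}, and $\calM_\infty\to\calM_K$ is a $K$-torsor.
\end{enumerate}
Therefore
\begin{equation}\label{eq:towers}
[\bbP^{n-1}_{\breve L}/K]\simeq[\calM_\infty/(G\times K)]\simeq[\calM_K/G].
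\end{equation}
For a smooth representation $\pi$ of $G$, Scholze's sheaf $\calF_\pi$ is obtained from the torsor in (1). Under \eqref{eq:towers} it is the sheaf denoted by $\pi$ in \S~\ref{sec:finite}.

\begin{lemma}\label{lem:assDr}
The action of $G$ on $\calM_K$ satisfies Assumption~\ref{ass}.
\end{lemma}
\begin{proof}
Let $\Omega$ be the Drinfeld space of dimension $n-1$. The space $\calM_K$ is finite \'etale over $\Omega_{\breve L}\times\bbZ$, and $G$ acts continuously on it. The action on $\Omega$ is the usual one, possibly composed with $g\mapsto{}^tg^{-1}$ according to conventions. The action on $\bbZ$ is the translation by $\pm v_L(\det g)$. See \cite[Thm.~3.72]{RZ96} and \cite[\S~3.4]{LSW26b}.

By \cite[\S~1]{SS91}, the space $\Omega$ has a Stein exhaustion by $\GL_n(\calO_L)$-stable affinoids $\Omega_r$. There is an equivariant map from $\Omega$ to the building of $\mathrm{PGL}_n(L)$. Each $\Omega_r$ has bounded image, and the preimage of a bounded set lies in some $\Omega_r$. The action of $\mathrm{PGL}_n(L)$ on the building is proper and cocompact. A uniformizer in the centre of $G$ translates $\bbZ$ by $\pm n$. So we may take for $U_r$ the preimage of $\Omega_{r+r_0}\times[-r-n,r+n]$, with $r_0$ large.
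\end{proof}

\subsection{Locally algebraic vectors}
Let $W$ be a finite-dimensional locally algebraic representation of $K$ over $\Qp$. This means that its restriction to an open subgroup comes from an algebraic representation of $D^\times$, viewed as a group over $\Qp$. Choose a $K$-stable lattice $W^\circ$. The dual lattice defines a $\Zp$-local system $\bbL_W$ on the stack \eqref{eq:towers}.

\begin{lemma}\label{lem:LW}
The local system $\bbL_W$ is de Rham.
\end{lemma}
\begin{proof}
Up to duality, the local system attached to the regular representation of $D^\times$ on $D$ is the rational Tate module of the universal $p$-divisible group. Its stalks at classical points are de Rham \cite{Fon82}. The regular representation is faithful and $D^\times$ is reductive. So every algebraic representation is a direct summand of a sum of tensor products of it and its dual. The de Rham property can be checked after a finite extension of the field. Hence the stalks of $\bbL_W$ at classical points are de Rham.

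By Liu--Zhu \cite[Thm.~1.5]{LZ17}, a local system on a connected smooth rigid space over a finite extension of $\Qp$ is de Rham if its stalk at one classical point is. The quotient of the Drinfeld tower by a central uniformizer descends to $L$ \cite[Thm.~3.49]{RZ96}, so the theorem applies to this quotient. We conclude by pulling back to $\calM_K$.
\end{proof}

Let $\calE_W$ be the filtered connection associated with $\bbL_W$, and put $\DR_W=\DR(\calE_W)(\calM_K)$.

\begin{definition}
For an admissible unitary Banach representation $\Pi$ of $G$, we put
\begin{align*}
\calS^i(\Pi)&=\Big(\varprojlim_sH^i(\bbP^{n-1}_C,\calF_{\Pi^\circ/p^s})\Big)[1/p],\\
H^i_K(W,\Pi)&=\Big(\varprojlim_sH^i([\bbP^{n-1}_C/K],\bbL_W\otimes\calF_{\Pi^\circ/p^s})\Big)[1/p].
\end{align*}
\end{definition}

The Weil descent datum of the Lubin--Tate tower gives actions of the Weil group of $L$. On $\calS^i(\Pi)$ the action extends to $\Gal_L$ by \cite[Thm.~1.1]{Sch18}. On $H^i_K(W,\Pi)$ it extends because the groups in the limit are finite.

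\begin{theorem}\label{thm:LT}
The representation $H^i_K(W,\Pi)$ of $\Gal_L$ is finite-dimensional and de Rham. There is a natural filtered isomorphism
\[
\breve L\otimes_L\big(H^i_K(W,\Pi)\otimes B_{\dR}\big)^{\Gal_L}\simeq H^i(G,\DR_W\ho\Pi).
\]
The spectral sequence of the Hodge filtration on the right-hand side degenerates at $E_1$, and there is an isomorphism, equivariant for the inertia group,
\[
H^i_K(W,\Pi)\otimes_{\Qp}C\simeq\bigoplus_jH^i(G,\gr^j\DR_W\ho\Pi)\otimes_{\breve L}C(-j).
\]
\end{theorem}
\begin{proof}
By \eqref{eq:towers}, we have $H^i_K(W,\Pi)=H^i([\calM_K/G]_C,\bbL_W\otimes\Pi)$ as representations of the inertia group $\Gal_{\breve L}$. Theorem~\ref{thm:dR} and Proposition~\ref{prop:HT} apply by Lemmas~\ref{lem:assDr} and~\ref{lem:LW}. For every representation $V$ of $\Gal_L$, one has $\breve L\otimes_L(V\otimes B_{\dR})^{\Gal_L}=(V\otimes B_{\dR})^{\Gal_{\breve L}}$. In particular, $V$ is de Rham if and only if its restriction to inertia is.
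\end{proof}

\begin{lemma}\label{lem:HS}
There is a $\Gal_L$-equivariant spectral sequence \eqref{eq:HS}.
\end{lemma}
\begin{proof}
Put $T^b_s=H^b(\bbP^{n-1}_C,\calF_{\Pi^\circ/p^s})$. This is an admissible smooth representation of $K$ by \cite[Thm.~1.1]{Sch18}. The cover $\bbP^{n-1}_C\to[\bbP^{n-1}_C/K]$ gives spectral sequences
\[
H^a(K,(W^\circ)^\vee\otimes T^b_s)\Longrightarrow H^{a+b}([\bbP^{n-1}_C/K],\bbL_W\otimes\calF_{\Pi^\circ/p^s}).
\]
All their terms are finite, so we may pass to the inverse limit over $s$.

The representations $T_s^b$ are Artinian, so they satisfy the Mittag-Leffler condition. Put $T^b=\varprojlim_sT^b_s$. Then $T^b$ is the cohomology of the derived inverse limit, and the kernel of $T^b\to T^b_s$ is $p^sT^b$. So the inverse limit topology on $T^b$ is the $p$-adic one, and the limit of the $E_2$-terms is $H^a(K,(W^\circ)^\vee\otimes T^b)$. It remains to invert $p$.
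\end{proof}

\begin{corollary}\label{cor:underived}
Let $i\geq0$.
\begin{enumerate}
\item Suppose that $H^{i+1-b}(K,W^\vee\otimes\calS^b(\Pi))=0$ for all $b<i$. Then $\Hom_K(W,\calS^i(\Pi))$ is de Rham.
\item Suppose that $\calS^b(\Pi)=0$ for all $b\neq i$. Then $H^a(K,W^\vee\otimes\calS^i(\Pi))$ is de Rham for every $a$.
\end{enumerate}
\end{corollary}
\begin{proof}
In case (1), all differentials leaving $E_2^{0,i}$ in \eqref{eq:HS} vanish, so $E_2^{0,i}$ is a quotient of $H^i_K(W,\Pi)$. In case (2), we have $E_2^{a,i}=H^{a+i}_K(W,\Pi)$. We conclude by Theorem~\ref{thm:LT}.
\end{proof}

\subsection{Smooth vectors}
Suppose now that $W$ is smooth, and let $K'\subset K$ be an open normal subgroup acting trivially on it. Then $\DR_W=\Hom_K(W,\Omega^\bullet(\calM_{K'}))$, filtered by the degree of forms. We put $H^b_{\dR}[W]=\Hom_K(W,H^b_{\dR}(\calM_{K'}))$.

We use a result of Gro\ss e-Kl\"onne \cite[Cor.~3.2]{GK04}. The differentials of the de Rham complex of a smooth Stein space $\bigcup_rU_r$ have closed image. Its cohomology groups are the inverse limits of the overconvergent de Rham cohomology groups of the $U_r$, which are finite-dimensional.

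\begin{lemma}\label{lem:product}
Let $K_0\subset G$ be a compact open subgroup. As a topological $K_0$-module, $H^b_{\dR}[W]$ is a countable product of finite-dimensional smooth representations.
\end{lemma}
\begin{proof}
After conjugation we may assume that $K_0\subset\GL_n(\calO_L)$. Then $K_0$ and $K$ stabilize the affinoids $U_r\subset\calM_{K'}$ of Lemma~\ref{lem:assDr}. The action of $K_0$ on $\Omega^b(U_{r+1})$ is locally analytic, by the proof of \cite[Lem.~3.5]{LSW26b}. Let $\omega$ be a closed form on $U_{r+1}$. For $\mathfrak x$ in a small enough lattice of $\mathrm{Lie}\,G$, Cartan's formula gives
\[
\exp(\mathfrak x)\omega-\omega=d\,i_{\mathfrak x}\Big(\sum_{s\geq1}\frac{\mathfrak x^{s-1}\omega}{s!}\Big),
\]
where $i_{\mathfrak x}$ is the contraction with the vector field defined by $\mathfrak x$. So $K_0$ acts smoothly on the image of $H^b_{\dR}(\calM_{K'})$ in the overconvergent cohomology of $U_r$. Hence $H^b_{\dR}[W]$ is a countable inverse limit of finite-dimensional smooth representations, with surjective transition maps. These maps split, and the lemma follows.
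\end{proof}

\begin{theorem}\label{thm:smooth}
Let $W$ be smooth.
\begin{enumerate}
\item There is a spectral sequence
\[
E_2^{a,b}=H^a(G,H^b_{\dR}[W]\ho\Pi)\Longrightarrow\big(H^{a+b}_K(W,\Pi)\otimes B_{\dR}\big)^{\Gal_{\breve L}}.
\]
\item Suppose that $H^a(K_0,\Pi)=0$ for all $a$ and all compact open subgroups $K_0\subset G$. Then $H^i_K(W,\Pi)=0$ for all $i$, and $H^a(G,\Omega^j(\calM_K)\ho\Pi)=0$ for all $a$ and $j$.
\end{enumerate}
\end{theorem}
\begin{proof}
The differentials of $\DR_W$ have closed image, so the cohomology groups of $\DR_W\ho\Pi$ are the Fr\'echet spaces $F^b=H^b_{\dR}[W]\ho\Pi$. By Theorem~\ref{thm:LT}, assertion (1) is the hypercohomology spectral sequence.

We prove (2). Let $\tau$ be a finite-dimensional smooth representation of $K_0$ over $\breve L$, trivial on an open subgroup $K_1$. The complex of Banach spaces $\calC(K_1^\bullet,\Pi)$ is exact, so $\calC(K_1^\bullet,\tau\ho\Pi)$ is exact. Restriction to $K_1$ is injective on cohomology, so $H^a(K_0,\tau\ho\Pi)=0$ for all $a$. Cohomology and $-\ho\Pi$ commute with countable products. By Lemma~\ref{lem:product}, we get $H^a(K_0,F^b)=0$ for all $a$, $b$ and $K_0$.

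The $G$-module $F^b$ has a topologically split resolution by the modules $\calC((G/K_0)^{r+1},F^b)$, $r\geq0$. Each of them is a product of modules coinduced from the restrictions of $F^b$ to compact open subgroups. By Shapiro's lemma they have no $G$-cohomology. So $H^a(G,F^b)=0$ for all $a$ and $b$. By (1), the filtered module of $H^i_K(W,\Pi)$ is zero. This representation is de Rham, so it is zero. The last assertion follows from the Hodge--Tate decomposition for $W=\mathbf1$.
\end{proof}

\begin{remark}
Suppose that $\Pi$ is a direct summand of $\calC(K_0,\Qp)^{\oplus e}$ as a representation of some compact open subgroup $K_0$. Then $\Pi$ has no higher cohomology for any compact open subgroup. So if $H^i_K(W,\Pi)\neq0$ for a smooth $W$, then $\Pi$ contains non-zero smooth vectors.
\end{remark}

\begin{remark}
Suppose that $H^b_{\dR}[W]=0$ for $b\neq n-1$. Then Theorem~\ref{thm:smooth}(1) shows that $H^i_K(W,\Pi)=0$ for $i<n-1$, and that
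\[
\dim_{\Qp}H^{n-1}_K(W,\Pi)=\dim_{\breve L}\big(H^{n-1}_{\dR}[W]\ho\Pi\big)^G.
\]
For $n=2$, the de Rham cohomology of the tower is described in \cite{CDN20} in terms of the classical Jacquet--Langlands correspondence.
\end{remark}

\end{document}
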